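\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\CC}{\mathbb C}\newcommand{\RR}{\mathbb R}\newcommand{\QQ}{\mathbb Q}
\newcommand{\ZZ}{\mathbb Z}\newcommand{\FF}{\mathbb F}\newcommand{\DD}{\mathbb D}
\newcommand{\gG}{\mathfrak g}\newcommand{\kK}{\mathfrak k}\newcommand{\pP}{\mathfrak p}
\newcommand{\tT}{\mathfrak t}\newcommand{\cC}{\mathfrak c}\newcommand{\lL}{\mathfrak l}
\newcommand{\Mm}{\mathcal M}\newcommand{\Nn}{\mathcal N}\newcommand{\Kk}{\mathcal K}
\newcommand{\Rr}{\mathcal R}\newcommand{\Zz}{\mathcal Z}\newcommand{\Cc}{\mathcal C}
\newcommand{\reg}{\mathrm{reg}}\newcommand{\irr}{\mathrm{irr}}\newcommand{\ani}{\mathrm{ani}}
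\DeclareMathOperator{\ad}{ad}\DeclareMathOperator{\Ad}{Ad}\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\ord}{ord}\DeclareMathOperator{\rk}{rk}\DeclareMathOperator{\codim}{codim}
\DeclareMathOperator{\SL}{SL}\DeclareMathOperator{\PGL}{PGL}\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\Sp}{Sp}\DeclareMathOperator{\SO}{SO}

\title{Higgs bundles for Langlands dual split real groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $G$ and $G^\vee$ be the split real forms of Langlands dual complex semisimple Lie groups, for instance $\Sp(2n,\RR)$ and $\SO(n+1,n)$. We prove that their character varieties on a punctured surface, with matching generic loxodromic boundary holonomy, have isomorphic cohomology in every degree, over any field of characteristic different from $2$. On a closed surface of genus $g$, their spaces of irreducible representations have the same Betti numbers up to degree $2g-c$, where $c$ depends only on $G$. Both results come from an isomorphism between the direct images under the two Hitchin maps, which holds for reduced cameral covers with arbitrary singularities.
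\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Franco, Garc\'ia-Prada and Newstead \cite{FGN} described the moduli space of topologically trivial Higgs bundles for a real group over an elliptic curve $X$, together with its Hitchin fibration. For a split group the generic fibre is finite. If all topological types are allowed, it is the group of $2$-torsion points of $X\otimes_\ZZ\Lambda$, where $\Lambda$ is the cocharacter lattice of the complexified group. The Weil pairing identifies its character group with the generic fibre for the split form of the Langlands dual group. We show here that this is the simplest case of a mirror symmetry between split real groups, which holds in every genus and equates the cohomology of their character varieties.

The statement needs some notation. Let $G^\CC$ be a connected complex semisimple group with Weyl group $W$. Let $G$ be the group of real points of its split form, which may be disconnected, and let $G^\vee$ be obtained in the same way from the Langlands dual of $G^\CC$. We identify the split Cartan subalgebras of $G$ and $G^\vee$ by a $W$-invariant inner product and denote them by $\tT_\RR$. The sum of the positive coroots, evaluated at $-1$, is a central element $\epsilon_G\in G$ of order at most $2$.

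Let $\Sigma$ be a compact Riemann surface of genus $g$ and let $D=\{x_1,\dots,x_k\}\subset\Sigma$, with $k\ge1$ and $2g-2+k>0$. A tuple $u=(u_1,\dots,u_k)$ of regular elements of $\tT_\RR$ is \emph{generic} if $\sum_i\varpi(w_iu_i)\neq0$ for every fundamental weight $\varpi$ and all $w_i\in W$. This condition is the same for $G$ and $G^\vee$. Fix $\nu\in\{0,1\}^k$ with $\sum\nu_i\equiv k\pmod 2$. With $c_i$ a loop around $x_i$, set
\[
\Rr(G;\nu,u)=\{\rho:\pi_1(\Sigma\setminus D)\to G\ :\ \rho(c_i)\text{ is conjugate to }\epsilon_G^{\nu_i}\exp(u_i)\}/G .
\]
When $k$ is even one can take $\nu=0$. Our main theorem compares these spaces.

\begin{theorem}[{\bf Theorem \ref{tm punctured}}]\label{t1}
Let $u$ be generic and let $\FF$ be a field of characteristic different from $2$. Then, for every $j$,
\[
H^j(\Rr(G;\nu,u),\FF)\cong H^j(\Rr(G^\vee;\nu,u),\FF).
\]
\end{theorem}

This applies to $\SL(n,\RR)$ and $\PGL(n,\RR)$. It also applies to $\Sp(2n,\RR)$ and $\SO(n+1,n)$, whose Lie algebras differ for $n\ge3$. All connected components are included, and the cohomology is the ordinary one, with no orbifold correction. The two spaces need not be homotopy equivalent (Remark \ref{rm example}).

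For a closed surface, let $\Rr^\irr(G)$ be the space of $G$-conjugacy classes of representations $\pi_1(\Sigma)\to G$ whose image lies in no proper parabolic subgroup of $G^\CC$. Let $d$ be the dimension of the symmetric space of $G$, which is also that of $G^\vee$.

\begin{theorem}[{\bf Theorem \ref{tm closed}}]\label{t2}
For $j\le 2(g-d-1)$ one has
\[
H^j(\Rr^\irr(G),\QQ)\cong H^j(\Rr^\irr(G^\vee),\QQ).
\]
\end{theorem}

Both statements follow from Theorem \ref{tm duality}, which identifies the direct images of the constant sheaf under the Hitchin maps of $G$ and $G^\vee$. That theorem is finer than Theorem \ref{t1}. It exchanges the local monodromy of a $G$-Higgs bundle at a puncture with a rank one local system on the moduli stack for $G^\vee$, and so it has content for self-dual groups such as $E_8$. We also prove that the Hitchin map of a split group is semismall over the locus of reduced cameral covers when the twist has degree greater than $2g-2$ (Corollary \ref{co semismall}). Our method does not reach Higgs fields whose discriminant vanishes identically. These do not occur in Theorem \ref{t1}, but they do on a closed surface, where we obtain only a range of degrees.

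\

Hausel and Thaddeus \cite{HT} conjectured that the moduli spaces of Higgs bundles for $\SL(n,\CC)$ and $\PGL(n,\CC)$ have the same stringy Hodge numbers. This was proved by Groechenig, Wyss and Ziegler \cite{GWZ}, and at the level of sheaves by Maulik and Shen \cite{MS}. Donagi and Pantev \cite{DP} showed that the generic Hitchin fibres of dual complex groups are dual. In the complex case, one passes from generic to singular fibres by $p$-adic integration or by Ng\^o's support theorem \cite{Ngo}.

Higgs bundles for split real groups were studied by Hitchin in \cite{Hi}. Schaposnik \cite{Sch} showed that they meet a generic Hitchin fibre in its points of order two, and Garc\'ia-Prada and Pe\'on-Nieto \cite{GP} gave a cameral description for quasi-split groups. In mirror symmetry, real forms are usually viewed as branes whose duals are sheaves on the complex moduli space \cite{BaS}. The comparison made here, between two real groups, is of a different kind. The closest earlier results that we know of are those of Biswas, Garc\'ia-Prada and Hurtubise \cite{BGH}, who compare the numbers of real components of generic dual Hitchin fibres under anti-holomorphic involutions, and of Arg\"uz and Prince \cite{AP} on the mod $2$ cohomology of $2$-torsion loci in Calabi--Yau threefolds.

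For a split group the generic fibre is finite, while special fibres can have large dimension. There is no family of abelian varieties to which Ng\^o's argument could be applied. We use instead a bound for orbital integrals on the isotropy representation. It shows that the Hitchin map is locally the restriction of a small map.

The paper is organized as follows. Section \ref{sc prelim} collects the facts that we need on split real forms and their Higgs bundles. Section \ref{sc isotropy} proves the bound on orbital integrals and deduces a property of the variety of pairs of elements with the same invariants. In Section \ref{sc hitchin} we construct the small map, show that its generic fibres for $G$ and $G^\vee$ are related by a finite Fourier transform, and prove Theorem \ref{tm duality}. Section \ref{sc flat} passes to representations.

We work over $\CC$, with sheaves in the classical topology, and dimensions are complex unless they refer to real groups or their symmetric spaces. Throughout, $\FF$ is a field of characteristic different from $2$. By relative GAGA, the analytifications of our moduli stacks classify holomorphic families.

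\section{Preliminaries}\label{sc prelim}

\subsection{Split real forms}

Let $T\subset G^\CC$ be a maximal torus with Lie algebra $\tT$ of dimension $r$, and let $N$ be the number of positive roots. The Cartan involution of $G$ extends to an involution $\theta$ of $G^\CC$, and we may assume that it inverts $T$. Its fixed group $K$ is the complexification of a maximal compact subgroup of $G$. Write $\gG=\kK\oplus\pP$ for the corresponding decomposition of the Lie algebra of $G^\CC$, so that $\tT\subset\pP$. Set
\[
M=T\cap K=\{t\in T:t^2=1\}.
\]
The analogous group $M^\vee$ for $G^\vee$ is the character group of $M$.

We use the following results of Kostant and Rallis \cite{KR}. Restriction gives $\CC[\pP]^K=\CC[\tT]^W$, and hence a map
\[
\chi:\pP\longrightarrow\cC=\tT/W\cong\CC^r .
\]
If $d_1,\dots,d_r\ge2$ are the degrees of the basic invariants, then
\begin{equation}\label{eq dim}
\dim\kK=N,\qquad d=\dim\pP=N+r=\textstyle\sum_j d_j .
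\end{equation}
Let $\Delta\in\CC[\cC]$ be the product of all the roots. It is a reduced polynomial of degree $2N$. The space $\cC$ is the same for $G$ and $G^\vee$, and so is $\Delta$ up to a scalar. Over $\{\Delta\ne0\}$ each fibre of $\chi$ is a single orbit $K/M$. Thus $[\pP/K]\to\cC$ is there a gerbe, banded by the local system $\underline M$ associated to the $W$-cover $\tT\to\cC$ and the $W$-module $M$.

An element of $\pP$ is \emph{regular} if its stabilizer in $K$ is finite, or equivalently if $\chi$ is a submersion at it. By \eqref{eq dim}, the map $[\pP^\reg/K]\to\cC$ is \'etale. There are finitely many nilpotent orbits in $\pP$. Each nilpotent $e$ belongs to an $\mathfrak{sl}_2$-triple $(e,h,f)$ with $h\in\kK$ and $f\in\pP$, where we allow the zero triple. If $e$ is regular, then $\chi$ maps $e+\pP^f$ isomorphically onto $\cC$, where $\pP^f$ is the centralizer of $f$. We denote the inverse by $\kappa$.

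Let $y\in\pP$ have semisimple part $y_s\in\tT$. Let $\lL$, $K_\lL$ and $W_\lL$ be the centralizers of $y_s$ in $\gG$, $K$ and $W$. A small neighbourhood $V$ of $\chi(y)$ can be regarded as an open subset of $\tT/W_\lL$. On it $\Delta$ is a unit times the discriminant $\Delta_\lL$ of $\lL$, and Luna's slice theorem gives
\begin{equation}\label{eq luna}
\chi^{-1}(V)\cong K\times^{K_\lL}\chi_\lL^{-1}(V),\qquad \chi_\lL:\lL\cap\pP\to\tT/W_\lL .
\end{equation}

\begin{remark}\label{rm rank one}
Suppose that the roots of $\lL$ are $\pm\alpha$. Then $\lL\cap\pP=\ker\alpha\oplus\CC^2$, and $\CC^2$ has coordinates $(\beta,\gamma)$ in which $\tT$ is $\{\beta=\gamma\}$ and $\Delta_\lL$ is a multiple of $\beta\gamma$. The group $K_\lL$ is generated by $M$ and by its identity component, which is the image of $\CC^*=\SO(2,\CC)\subset\SL(2,\CC)$. An element $\lambda\in\CC^*$ acts by $(\lambda^2\beta,\lambda^{-2}\gamma)$, and $-1\in\CC^*$ maps to $\alpha^\vee(-1)$. An element $m\in M$ acts trivially if $\alpha(m)=1$, and exchanges $\beta$ and $\gamma$ if $\alpha(m)=-1$.
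\end{remark}

\begin{lemma}\label{lm simple}
If $\Delta\circ\chi$ vanishes at $y\in\pP$ and has non-zero differential there, then $y$ is regular.
\end{lemma}

\begin{proof}
By \eqref{eq luna}, $\Delta_\lL$ has a linear term when it is written in the basic invariants of $W_\lL$. Hence the number of roots of $\lL$ is one of the degrees of $W_\lL$, which forces $\lL$ to have semisimple rank one. In the notation of Remark \ref{rm rank one} the hypothesis gives $(\beta,\gamma)\ne0$, so the stabilizer is finite.
\end{proof}

\subsection{Higgs bundles with framing}

In this subsection and in Section \ref{sc hitchin}, the genus is arbitrary and $D$ may be empty. Let $\Sigma_D$ be the orbifold with a point of order $2$ at each $x_i$. Let $L$ be a line bundle on $\Sigma$, and fix $\nu\in\{0,1\}^k$ with $\sum\nu_i\equiv\deg L\pmod2$. If $D=\emptyset$, this means that $\deg L$ is even. Choose a square root $L^{1/2}$ on $\Sigma_D$ on which the isotropy group at $x_i$ acts by $(-1)^{\nu_i}$.

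An $L$-twisted \emph{$G$-Higgs bundle} is a pair $(E,\Phi)$, where $E$ is a $K$-bundle on $\Sigma_D$ and $\Phi\in H^0(E(\pP)\otimes L)$. Its invariants $a=\chi(\Phi)$ form a section of
\[
\cC_L=\textstyle\bigoplus_jL^{d_j}
\]
over $\Sigma$. Conversely, let $a$ be such a section. The element $h$ of a regular triple integrates to a cocharacter of $K$ whose value at $-1$ is $\epsilon_G$. Extending the structure group of $L^{-1/2}$ by this cocharacter and applying $\kappa$ to $a$, one obtains a Higgs bundle with invariants $a$. This is the \emph{Hitchin section} \cite{Hi}, and we denote it by $\kappa(a)$. On the open set where $\Delta(a)\neq0$, taking isomorphisms with $\kappa(a)$ gives an equivalence
\begin{equation}\label{eq torsors}
\{\text{Higgs bundles with invariants }a\}\simeq\{\underline M_a\text{-torsors}\},\qquad\underline M_a=a^*\underline M .
\end{equation}

Let $B$ be the variety of tuples $(a,s_1,\dots,s_k)$, where $\Delta(a)\not\equiv0$ and $s_i\in\tT\otimes L_{x_i}$ is a regular element lying over $a(x_i)$. It is \'etale over $H^0(\Sigma,\cC_L)$, and we usually denote its points by $a$. For $x\in\Sigma\setminus D$, let $B_x\subset B$ be the open subset where $\Delta(a)(x)\ne0$.

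A \emph{framing} at $x_i$ is an isomorphism between the fibres of $(E,\Phi)$ and $\kappa(a)$ at $x_i$. It need not respect the isotropy action. By means of $s_i$, the framings form an $M$-torsor, on which the generator of the isotropy group acts as an element $m_i\in M$. We call $m=(m_i)\in M^k$ the \emph{type}. Type $1$ means that the isotropy acts on $E_{x_i}$ by $\epsilon_G^{\nu_i}$.

Let $\Mm(G)$ be the algebraic stack of Higgs bundles with framings at all the $x_i$, and let
\[
b:\Mm(G)\longrightarrow B
\]
be the Hitchin map. The type is locally constant, and $M^k$ acts by changing the framings. Hence
\[
Rb_*\FF=\bigoplus_{m\in M^k,\ n\in(M^\vee)^k}\Kk_G(m,n),
\]
where $\Kk_G(m,n)$ comes from the Higgs bundles of type $m$, and $M^k$ acts on it by the character $n$.

\begin{proposition}\label{pr proper}
\
\begin{enumerate}
\item $\Mm(G)$ is a Deligne--Mumford stack whose automorphism groups are $2$-groups, and $b$ is proper.
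\item The map $b$ is \'etale at the points where $\Phi$ is everywhere regular.
\item If $\deg L>2g-2$, then $\Mm(G)$ is smooth of dimension $\dim B$.
\end{enumerate}
\end{proposition}

\begin{proof}
By \eqref{eq torsors}, automorphism groups embed in $M$. To prove boundedness, pull back by a finite flat map $\Sigma'\to\Sigma_D$ from a smooth curve, chosen so that it trivializes all the $\pi_0(K)$-bundles on $\Sigma_D$. Pull-back of bundles is a morphism of finite type. It is therefore enough to bound the Harder--Narasimhan types $\mu$ of the resulting $K^0$-bundles. The canonical reduction filters $E(\pP)$ with semistable quotients of slopes $\lambda(\mu)$, where $\lambda$ runs over the weights of $\pP$. So $\Phi$ involves only weights with $\lambda(\mu)\ge-\deg L|_{\Sigma'}$.

Suppose that the types are unbounded, and let $\xi$ be a limit of $\mu/|\mu|$ with $|\mu|\to\infty$. Then some $y\in\pP$ with $\Delta(\chi(y))\ne0$ involves only weights with $\lambda(\xi)\ge0$. The limit of $\exp(-t\xi)y$ as $t\to\infty$ lies in the same fibre of $\chi$ and is fixed by $\xi\neq0$. This is impossible, so $\Mm(G)$ is of finite type.

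We check the valuative criterion. Let $R$ be a discrete valuation ring, let $a\in B(R)$, and take a Higgs bundle over the fraction field. After adjoining a square root of the uniformizer, the torsor \eqref{eq torsors} is unramified along the special fibre, since $M$ has exponent $2$. It therefore extends over $\{\Delta(a)\ne0\}$. The Higgs bundle is now defined outside finitely many points of a regular surface, none of them an orbifold point. Since $K$ is reductive, $E$ extends across these points, and then so does $\Phi$. Isomorphisms and framings extend uniquely in the same way. This proves (1).

Statement (2) holds because $[\pP^\reg/K]\to\cC$ is \'etale.

For (3), let $Q$ be the cokernel of the injective map $\ad\Phi:E(\kK)\to E(\pP)\otimes L$. Near $D$ it is identified with $\cC_L$ by $d\chi$, so it is a sheaf on $\Sigma$. The tangent and obstruction spaces are $H^0(Q)$ and $H^1(Q)$. The dual of the latter consists of the sections $\Psi$ of $E(\pP)\otimes L^{-1}\otimes\Omega^1_\Sigma$ with $[\Phi,\Psi]=0$. Such a $\Psi$ is generically semisimple, and its invariants vanish for degree reasons. Hence $\Psi=0$. By \eqref{eq dim}, $Q$ and $\cC_L$ have the same rank and degree. Finally $H^1(\cC_L)=0$, because $\deg L\ge0$ when $B$ is non-empty.
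\end{proof}

\section{The isotropy representation}\label{sc isotropy}

\subsection{Slodowy slices}

Let $(e,h,f)$ be a triple as above and let $S=e+\pP^f$. The group $\CC^*$ acts on $S$ by $\tau\cdot y=\tau^2\Ad(\tau^{-h})y$. This action fixes $e$ and has positive weights on $\pP^f$. Denote their sum by $w(e)$. The inequality $w(e)>d$ underlies Sekiguchi's work on invariant eigendistributions \cite{Sek}. We need a stronger one, which we deduce from the following bound.

\begin{theorem}[Serre \cite{Se}; see \cite{GGR} for proofs]\label{tm serre}
Every element $c$ of a compact Lie group of rank $r$, not necessarily connected, satisfies $\tr\Ad(c)\ge-r$.
\end{theorem}

\begin{remark}
We apply this to automorphisms in the component of $\theta$. The cases where these are outer are easy to check separately. For $c$ unitary, $X\mapsto-cX^tc^{-1}$ has trace $1-\tr(c\bar c)\ge-n$ on $\mathfrak{sl}_{n+1}$. An element $c\in\mathrm O(2n)$ has trace $\frac12((\tr c)^2-\tr c^2)\ge-n$ on $\mathfrak{so}_{2n}$. An outer automorphism of compact $\mathfrak e_6$ is induced by an element of compact $E_7$ whose trace is smaller by $1$.
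\end{remark}

\begin{lemma}\label{lm weights}
If $\gG\neq0$, then $w(e)>d+r$ for every nilpotent $e\in\pP$.
\end{lemma}

\begin{proof}
Let $p_j$ and $k_j$ be the dimensions of the $j$-eigenspaces of $\ad h$ on $\pP$ and $\kK$, and put $\delta_j=p_j-k_j$. These numbers are even functions of $j$, and $\sum_{j\in\ZZ}\delta_j=r$. For $j>0$ odd, $(\ad e)^j$ is an isomorphism between the eigenspaces of $\gG$ for $-j$ and $j$ which exchanges $\kK$ and $\pP$. So $\delta_j=0$ for $j$ odd. For $j\ge0$, the $(-j)$-eigenspace of $\pP^f$ has dimension $p_j-k_{j+2}$. Hence
\begin{equation}\label{eq w}
w(e)=\sum_{j\ge0}(j+2)(p_j-k_{j+2})=d+p_0+k_1+\sum_{j\ge1}j\delta_j .
\end{equation}

The automorphisms $\theta\circ\exp(\sqrt{-1}\,t\ad h/2)$, for $t\in\RR$, lie in a maximal compact subgroup of $\mathrm{Aut}(\gG)$. By Theorem \ref{tm serre},
\[
F(t)=r+\tr\big(\theta\circ\exp(\sqrt{-1}\,t\ad h/2)\big)=2\sum_{j\ge1}\delta_{2j}(1-\cos jt)\ \ge0 .
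\]
The mean of $F$ over the circle is $r-\delta_0$, and the mean of $(1-\cos jt)/(1-\cos t)$ is $j$. Therefore
\[
\sum_{j\ge1}j\delta_j=\frac1{2\pi}\int_0^{2\pi}\frac{F(t)}{1-\cos t}\,dt\ \ge\ \frac{r-\delta_0}2,
\]
and the inequality is strict unless $F\equiv0$. With \eqref{eq w} this gives
\[
w(e)-d\ \ge\ \tfrac12(r+p_0+k_0)\ \ge\ r,
\]
since the centralizer of $h$ has dimension at least $r$. Equality would require $p_0-k_0=r$ and $p_0+k_0=r$, so that $k_0=0$. Then $h=0$, hence $\kK=0$ and $\gG=0$.
\end{proof}

\subsection{Orbital integrals}

Let $dy$ and $da$ be translation invariant holomorphic volume forms on $\pP$ and $\cC$. For a holomorphic volume form $\omega$, we write $|\omega|^2$ for the associated measure.

\begin{proposition}\label{pr orbital}
There exists $\sigma$ with $0\le\sigma<\frac12$ such that, for every compact $C\subset\pP$,
\[
\chi_*\big(|dy|^2|_C\big)\le\mathrm{const}\cdot|\Delta|^{-\sigma}|da|^2 .
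\]
\end{proposition}

\begin{proof}
By Lemma \ref{lm weights} and \eqref{eq dim}, one has $w(e)-2d+N>0$. Choose $\sigma<\frac12$ so close to $\frac12$ that
\begin{equation}\label{eq sigma}
w(e)-2d+2N\sigma>0
\end{equation}
for every nilpotent $e$. We require the same for the non-zero derived algebras of the Levi subalgebras containing $\tT$. These are finitely many conditions.

Say that a holomorphic map from a manifold to $\cC$ is \emph{good} at a point if the bound holds for a smooth positive measure on some neighbourhood of that point. This property is unchanged by precomposition with a submersion. We show by induction on $\dim\gG$ that $\chi$ is good everywhere. At a point which is not nilpotent, this follows from \eqref{eq luna} and the induction hypothesis, since the centre of $\lL$ splits off as a direct factor.

Suppose that $\chi$ is not good at some nilpotent $e$, and take such an $e$ with orbit of maximal dimension. Since $\pP=[\kK,e]\oplus\pP^f$ and $\CC^*$ contracts $S$ to $e$, the map $K\times S\to\pP$ is a submersion and $S\cap Ke=\{e\}$. The orbit of any other nilpotent element of $S$ has $e$ in its boundary, so it has larger dimension. Thus $\chi|_S$ is good on $S\setminus\{e\}$.

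A punctured neighbourhood of $e$ in $S$ is covered by the sets $\tau\cdot C_0$, where $C_0\subset S\setminus\{e\}$ is compact and $\tau=1,\frac12,\frac14,\dots$. The map $\chi|_S$ is equivariant if $\tau$ acts on $\cC$ with weights $2d_j$. The action of $\tau$ multiplies volumes in $S$ by $\tau^{2w(e)}$, and volumes for $|\Delta|^{-\sigma}|da|^2$ by $\tau^{4d-4N\sigma}$. So the image of the measure on $\tau\cdot C_0$ is at most
\[
\mathrm{const}\cdot\tau^{2(w(e)-2d+2N\sigma)}\,|\Delta|^{-\sigma}|da|^2,
\]
with a constant independent of $\tau$. By \eqref{eq sigma} the sum over $\tau$ converges. Hence $\chi|_S$ is good at $e$, and so is $\chi$, a contradiction.
\end{proof}

\subsection{Pairs with the same invariants}

The variety $Y^\reg=\pP^\reg\times_\cC\pP^\reg$ is smooth over $\cC$. It carries the nowhere vanishing volume form
\[
\omega=\frac{dy_1}{da}\wedge\frac{dy_2}{da}\wedge da .
\]
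The group $\Gamma=K\times K\times\CC^*$ acts on $\omega$ by a character, which has finite order on $K\times K$ and weight $d$ on $\CC^*$. Let $Y$ be the closure of $Y^\reg$ in $\pP\times\pP$. Choose a $\Gamma$-equivariant projective resolution $\widetilde Y\to Y$ which is an isomorphism over $Y^\reg$, and such that $\widetilde Y\setminus Y^\reg$ is a divisor. Denote by $\widetilde\chi:\widetilde Y\to\cC$ the induced map.

The next statement is a terminality property. The proof combines the link between direct images of measures and singularities, familiar from \cite{AA}, with the age computation of the Reid--Tai criterion.

\begin{proposition}\label{pr terminal}
The divisor $R$ of $\omega$ on $\widetilde Y$ is effective, and its support is the whole of $\widetilde Y\setminus Y^\reg$.
\end{proposition}

\begin{proof}
Let $Z$ be a component of $\widetilde Y\setminus Y^\reg$ and put $A=1+\ord_Z\omega$. We must show that $A>1$. The function $\Delta\circ\widetilde\chi$ vanishes along $Z$, to some order $v$. If $v=1$, then $\Delta\circ\chi$ has non-zero differential at both projections of a general point of $Z$. Both are then regular by Lemma \ref{lm simple}, which is not the case. So $v\ge2$.

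Take coordinates $(z,z')$ on a small polydisc around a general point of $Z$, with $Z=\{z=0\}$. After a substitution $z=\zeta^l$, the map $\widetilde\chi$ lifts to a holomorphic map $X(\zeta,z')$ to $\tT$, and
\[
X(e^{2\pi\sqrt{-1}/l}\zeta,z')=w\,X(\zeta,z')
\]
for some $w\in W$. As the point is general, the stabilizer $W_0$ of $X(0,z')$ does not depend on $z'$. It contains $w$. Write $\tT=\tT^{W_0}\oplus\tT_0$ as a $W_0$-module and put $s=\dim\tT_0\ge1$.

Choose linear coordinates $X_1,\dots,X_s$ on $\tT_0$ which $w$ multiplies by $e^{2\pi\sqrt{-1}q_j}$, with $0<q_j\le1$. The functions $X_j(\zeta,z')$ vanish at $\zeta=0$, so equivariance gives
\begin{equation}\label{eq box}
|X_j|\le\mathrm{const}\cdot|z|^{q_j}.
\end{equation}
Since $w$ is real, $\sum q_j\ge s/2$. If $s=1$, then $\Delta$ is a unit times $X_1^2$, so \eqref{eq box} holds with $q_1$ replaced by $v/2$. In all cases \eqref{eq box} holds with $\sum q_j\ge1$.

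Let $P_\eta\subset\tT$ be the image under $X$ of the region $0<|z|\le\eta$. The pull-back of $|da|^2$ to $\tT$ is a constant times $|\Delta|\,|dX|^2$. By Fubini's theorem and Proposition \ref{pr orbital}, applied to both factors,
\[
\int_{0<|z|\le\eta}|\omega|^2\le\mathrm{const}\int_{P_\eta}|\Delta|^{1-2\sigma}|dX|^2\le\mathrm{const}\cdot\eta^{2\sum q_j+(1-2\sigma)v}.
\]
The left side is infinite if $A\le0$, and is comparable to $\eta^{2A}$ otherwise. Letting $\eta\to0$, we get $A\ge\sum q_j+(\frac12-\sigma)v>1$.
\end{proof}

\section{The Hitchin fibration}\label{sc hitchin}

\subsection{A small model}

We first treat a twist which is large compared with the singularities. The argument is a global form of the relation between terminal singularities and jet schemes \cite{EM}.

\begin{proposition}\label{pr estimate}
Fix $\ell\ge0$, and suppose that $\deg L$ is sufficiently large in terms of $G$, $g$ and $\ell$. For a point of $\Mm(G)\times_B\Mm(G)$, let $I\subset\Sigma$ be the set where at least one of the two Higgs fields is not regular. The points with
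\[
I\ne\emptyset\qquad\text{and}\qquad\sum_{y\in I}\ord_y\Delta(a)\le\ell
\]
lie in a countable union of substacks of dimension less than $\dim B$.
\end{proposition}

\begin{proof}
The pair of Higgs fields is a section of the bundle with fibre $Y$ associated to the $\Gamma$-bundle $(E_1,E_2,L)$. It lies in $Y^\reg$ outside the finite set $I$, which is disjoint from $D$. So it lifts uniquely to a section $\psi$ of the bundle with fibre $\widetilde Y$. The triples $(E_1,E_2,\psi)$ form an algebraic stack with countably many irreducible components. It is enough to bound its tangent spaces at the triples in question. We may ignore the framings and the $s_i$, which are \'etale data.

The tangent space is $H^0(Q)$, where $Q$ is the cokernel of the injective map
\[
E_1(\kK)\oplus E_2(\kK)\longrightarrow\psi^*T\widetilde Y .
\]
The differential of $\widetilde\chi$ gives a map $Q\to\cC_L$ which is an isomorphism outside $I$. In particular $Q$ is a sheaf of rank $r$ on $\Sigma$. The adjoint bundles have degree $0$. The character of $\omega$ and Proposition \ref{pr terminal} therefore give
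\[
\deg Q=d\deg L-\deg\psi^*R<d\deg L=\deg\cC_L .
\]

Since $\widetilde\chi$ is a submersion where $\Delta\ne0$, there is a constant $c$, depending only on $\widetilde Y$, such that $\Delta^c$ annihilates the cokernel of $d\widetilde\chi$. Hence the image of $Q$ contains $\cC_L(-Z)$, for an effective divisor $Z$ of degree at most $c\ell$. If $\deg L$ is large, then $H^1(\cC_L(-Z))=0$. The kernel of $Q\to\cC_L$ is torsion, so $H^1(Q)=0$. By Riemann--Roch, $h^0(Q)<h^0(\cC_L)=\dim B$.
\end{proof}

For a fixed $L$ the singularities are not small compared with $\deg L$. Simply enlarging $L$ does not help, as the Higgs field then acquires new zeros. We enlarge $L$ at a point and replace the Higgs bundle near that point by the Hitchin section, which is regular.

Let $L$ be arbitrary. Fix $x\in\Sigma\setminus D$ and a relatively compact open subset $U_0\subset B_x$. Choose a closed disc $\DD\subset\Sigma\setminus D$ around $x$ on which $\Delta(a)$ has no zeros for $a\in U_0$. Put $\ell=2N\deg L$ and $L'=L(2qx)$, with square root $L^{1/2}(qx)$. We take $q$ so large that $\deg L'>2g$ and that Proposition \ref{pr estimate} applies to $L'$ and $\ell$, for both $G$ and $G^\vee$.

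Let $\Mm'(G)\to B'$ and $\kappa'$ be the Hitchin map and the Hitchin section for $L'$. Let $U\subset B'$ be the open set of those $a$ such that
\begin{itemize}
\item $\Delta(a)$ has no zeros on $\partial\DD$, and the $W$-cover defined by $a$ is trivial there;
\item $\Delta(a)$ has exactly $\ell$ zeros outside $\DD$, counted with multiplicity.
\end{itemize}
The inclusion $L\subset L'$ embeds $U_0$ as a locally closed submanifold of $U$. Let $U^\circ\subset U$ be the subset where the $\ell$ zeros are simple. Its complement is a closed analytic subset, which is nowhere dense by Bertini's theorem.

Let $\widetilde\Nn(G)$ classify the objects of $\Mm'(G)$ over $U$ together with an isomorphism with $\kappa'(a)$ on a neighbourhood of $\DD$. Equivalently, it classifies Higgs bundles on the exterior of $\DD$, with framings at $D$ and an isomorphism with $\kappa'(a)$ near $\partial\DD$. The sections of $\underline M_a$ along $\partial\DD$ form a local system of groups on $U$, with fibre $M$, which acts by changing this last isomorphism. Let $\Nn(G)$ be the quotient space and let
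\[
\pi:\Nn(G)\longrightarrow U
\]
be the projection.

\begin{proposition}\label{pr small}
\
\begin{enumerate}
\item $\widetilde\Nn(G)$ is a complex manifold of dimension $\dim U$, and $\pi$ is proper.
\item Over $U_0$, the map $\pi$ is the Hitchin map on the coarse space of $\Mm(G)$.
\item The map $\pi$ is small, and it is a finite covering over $U^\circ$. Consequently $R\pi_*\FF[\dim U]$ is the intermediate extension of its restriction to $U^\circ$.
\end{enumerate}
\end{proposition}

\begin{proof}
By \eqref{eq torsors}, the isomorphisms with $\kappa'(a)$ near $\partial\DD$ form a finite \'etale cover of $\Mm'(G)|_U$, possibly empty over some components. Consider the locus where such an isomorphism extends over $\DD$. It is closed: after embedding $K$ in a special linear group and trivializing the family on $\DD$, it is given by the vanishing of negative Laurent coefficients. It is also open. Indeed, an isomorphism over $\DD$ is a lift of $\Phi:\DD\to\pP$ through the \'etale map
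\[
K\times\cC\to\pP,\qquad(c,a)\mapsto c\cdot\kappa(a),
\]
and such a lift over a compact disc deforms uniquely with $\Phi$. Thus $\widetilde\Nn(G)$ is finite \'etale over $\Mm'(G)|_U$. Its objects have no automorphisms, and (1) follows from Proposition \ref{pr proper}.

Let $a\in U_0$. Then $\kappa(a)=\kappa'(a)$ away from $x$. Filling in the disc with $\kappa(a)$ identifies $\widetilde\Nn(G)|_{U_0}$ with the space of objects of $\Mm(G)|_{U_0}$ equipped with an isomorphism with $\kappa(a)$ on $\DD$. As $\Delta(a)$ has no zeros on $\DD$, these isomorphisms exist and form a torsor under the group by which we divide. This proves (2).

Let $U_j\subset U$ be the set where the fibre has dimension at least $j\ge1$. By Proposition \ref{pr proper}(2), a point which is not isolated in its fibre has a Higgs field which fails to be regular somewhere. This can happen only outside $\DD$, where $\Delta(a)$ has $\ell$ zeros. Pairs of such points over $U_j$ form a set of dimension at least $\dim U_j+2j$. Proposition \ref{pr estimate} then gives
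\[
\dim U_j+2j<\dim U,
\]
so $\pi$ is small. Over $U^\circ$ all the Higgs fields are regular by Lemma \ref{lm simple}, so $\pi$ is a finite covering there. Finally, $\Nn(G)$ is locally the quotient of a complex manifold by a $2$-group, so $R\pi_*\FF[\dim U]$ is Verdier self-dual. Smallness gives the support condition for the intermediate extension, and duality gives the cosupport condition \cite{BBD}.
\end{proof}

\subsection{The generic fibre}

We begin with the local picture at a simple zero of the discriminant. It involves a root and its coroot in dual roles.

\begin{lemma}\label{lm local}
Let $a$ be a holomorphic map from a disc to $\cC$ such that $\Delta(a)$ has a single simple zero. Fix another point $q$ of the disc and a lift of $a(q)$ to $\tT$, and let the monodromy of the $W$-cover be the reflection in the root $\alpha$. Consider Higgs bundles on the disc with invariants $a$, together with an isomorphism with $\kappa(a)$ at $q$. There are exactly two isomorphism classes, labelled by $\zeta=\pm1$, and:
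\begin{enumerate}
\item the torsor \eqref{eq torsors} of the class $\zeta$ has monodromy $\alpha^\vee(\zeta)$ around the zero;
\item changing the isomorphism at $q$ by $m\in M$ multiplies $\zeta$ by $\alpha(m)$.
\end{enumerate}
\end{lemma}

\begin{proof}
By \eqref{eq torsors} we may shrink the disc, moving $q$ along a path. By \eqref{eq luna} we may then work in the situation of Remark \ref{rm rank one}. After trivializing the bundle, a Higgs field is a pair of functions $(\beta,\gamma)$ with $\beta\gamma=z$, where $z$ is a local coordinate. We normalize so that $z(q)=1$. The isomorphism at $q$ lets us require $(\beta,\gamma)(q)=(1,1)$. The remaining gauge transformations equal $1$ at $q$, so they take values in the identity component of $K_\lL$. One of $\beta$ and $\gamma$ is a unit, and thus there are two classes, represented by $(1,z)$ and $(z,1)$. Give the label $1$ to the class of $\kappa(a)$ with the identity isomorphism.

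On the punctured disc the two classes are related by $\lambda=z^{\pm1/2}$, whose monodromy is $\alpha^\vee(-1)$. By Remark \ref{rm rank one}, an element $m$ exchanges them exactly when $\alpha(m)=-1$.
\end{proof}

The local system $\pi_*\FF$ on $U^\circ$ decomposes, according to the type and the action of $M^k$, into summands $\mathcal L_G(m,n)$.

\begin{proposition}\label{pr fourier}
There is an isomorphism $\mathcal L_G(m,n)\cong\mathcal L_{G^\vee}(n,m)$.
\end{proposition}

\begin{proof}
Let $a\in U^\circ$, and let $y_1,\dots,y_\ell$ be the zeros of $\Delta(a)$ outside $\DD$. Remove from $\Sigma$ the interior of $\DD$ and small open discs around the $x_i$ and the $y_j$. This gives a compact oriented surface $P$ carrying the local system $\underline M_a$. Choose a base point on each boundary circle: $p_0$ on $\partial\DD$, $p_i$ on a fixed ray from $x_i$, and $q_j$ near $y_j$. Let
\[
V=H^1(P,\{p_i,q_j\};\underline M_a)
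\]
be the group of torsors trivialized at all the base points. We write it multiplicatively. For each base point $z$, identify the fibre of $\underline M_a$ with $M$ by a lift of $a(z)$ to $\tT$, using $s_i$ at $p_i$ for $i\ge1$. There are homomorphisms
\[
\iota_z:M\to V,\qquad\mu_z:V\to M .
\]
The first changes the trivialization at $z$, and the second is the monodromy around the circle through $z$.

Split each boundary circle into two arcs, one of them containing the base point. Let $A$ be the union of the arcs containing base points and $A'$ the union of the others. Poincar\'e--Lefschetz duality gives a perfect pairing
\[
H^1(P,A;\underline M_a)\times H^1(P,A';\underline M^\vee_a)\longrightarrow\{\pm1\}.
\]
Sliding the base points into $A'$ in the positive direction turns it into a perfect pairing between $V$ and the corresponding group $V^\vee$ for $G^\vee$. The coboundary $H^0(A)\to H^1(P,A)$ is adjoint to the restriction $H^1(P,A')\to H^1(A,\partial A)$, and likewise with $A$ and $A'$ exchanged. So $\iota_z$ is adjoint to $\mu_z^\vee$ and $\mu_z$ is adjoint to $\iota_z^\vee$, up to the monodromy of the local system around the circle through $z$. This monodromy is trivial at the $p_i$. At $q_j$ it is the reflection in a root $\alpha_j$, which fixes both $\alpha_j|_M$ and $\alpha_j^\vee(-1)$.

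Let $F_a$ be the set of isomorphism classes of Higgs bundles with invariants $a$ on the exterior of $\DD$, with framings at $D$ and an isomorphism with $\kappa'(a)$ at $p_0$. An $M$-torsor extends uniquely over an orbifold point of order $2$, and its monodromy is then the type. By gluing and Lemma \ref{lm local}, $F_a$ is the middle homology of the complex
\begin{equation}\label{eq complex}
M^\ell\xrightarrow{\ \partial\ }V\times\{\pm1\}^\ell\xrightarrow{\ \partial'\ }M^\ell,
\end{equation}
\[
\partial\big((m_j)_j\big)=\Big(\prod_j\iota_{q_j}(m_j),\ (\alpha_j(m_j))_j\Big),\qquad
\partial'(v,\zeta)=\big(\mu_{q_j}(v)\,\alpha_j^\vee(\zeta_j)\big)_j .
\]
Indeed, the kernel of $\partial'$ classifies these Higgs bundles with additional isomorphisms at the $q_j$, and $\partial$ describes how those isomorphisms change.

The dual of $\alpha_j:M\to\{\pm1\}$ is the corresponding coroot $\{\pm1\}\to M^\vee$ of $G^\vee$, and the dual of $\alpha_j^\vee$ is the corresponding root. Hence the Pontryagin dual of \eqref{eq complex} is the same complex for $G^\vee$, up to reflections acting on the outer terms. We obtain a perfect pairing
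\[
\langle\ ,\ \rangle:F_a\times F_a^\vee\longrightarrow\{\pm1\}.
\]
The maps $\iota_{p_i}$ and $\mu_{p_i}$ descend to $F_a$, and they are adjoint to $\mu_{p_i}^\vee$ and $\iota_{p_i}^\vee$ respectively. The pairing is locally constant in $a$ and in the choice of the small discs and of the $q_j$. These choices form a connected space, so the pairing does not depend on them.

The Fourier transform $f\mapsto\sum_vf(v)\langle v,\cdot\rangle$ is an isomorphism between the spaces of $\FF$-valued functions on $F_a$ and $F_a^\vee$, because $|F_a|$ is a power of $2$. Consider the functions supported on $\{\mu_{p_i}=m_i\}$ and transforming under $\iota_{p_i}$ by the character $n_i$, for $0\le i\le k$. By adjointness, their transforms are exactly the functions supported on $\{\mu^\vee_{p_i}=n_i\}$ and transforming under $\iota^\vee_{p_i}$ by $m_i$.

Finally, $\pi^{-1}(a)$ is the quotient of $\{\mu_{p_0}=1\}\subset F_a$ by $\iota_{p_0}(M)$. So for $m_0=1$ and $n_0=1$ these two spaces of functions are the stalks of $\mathcal L_G(m,n)$ and $\mathcal L_{G^\vee}(n,m)$.
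\end{proof}

\subsection{The duality theorem}

\begin{lemma}\label{lm exhaust}
Two algebraically constructible complexes on a quasiprojective variety $Z$ are isomorphic if they are isomorphic on every relatively compact open subset.
\end{lemma}

\begin{proof}
Call them $\Kk$ and $\Kk'$. Take a finite algebraic stratification, with connected strata, adapted to both and to $R\mathcal Hom(\Kk,\Kk')$. Let $Z_0$ be a large open sublevel set of a proper continuous semialgebraic function $Z\to[0,\infty)$. Then $Z_0$ meets all the strata. By semialgebraic triviality at infinity, restriction to $Z_0$ is bijective on $\mathrm{Hom}(\Kk,\Kk')$. So an isomorphism on $Z_0$ extends to a morphism on $Z$. Its cone has locally constant cohomology on the strata and vanishes on $Z_0$, so it is zero.
\end{proof}

\begin{theorem}\label{tm duality}
Let $L$ be a line bundle on $\Sigma$, of even degree if $D=\emptyset$.
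\begin{enumerate}
\item If $D\ne\emptyset$, then for all $m\in M^k$ and $n\in(M^\vee)^k$ there is an isomorphism on $B$
\[
\Kk_G(m,n)\cong\Kk_{G^\vee}(n,m).
\]
\item If $D=\emptyset$, the complexes $Rb_*\FF$ for $G$ and $G^\vee$ are isomorphic on each $B_x$. For $\FF=\QQ$, they are isomorphic on every Zariski open subset of $B$ over which both stacks are smooth. This includes $B$ itself if $\deg L>2g-2$.
\end{enumerate}
\end{theorem}

\begin{proof}
By Proposition \ref{pr small}(3), the isomorphism of Proposition \ref{pr fourier} extends to the corresponding summands of $R\pi_*\FF$ on $U$. Restrict it to $U_0$. By Proposition \ref{pr small}(2) and proper base change, $\Kk_G(m,n)$ and $\Kk_{G^\vee}(n,m)$ are isomorphic on every relatively compact open subset of every $B_x$.

If $D\neq\emptyset$, then $\Delta(a)(x_1)\ne0$ on the whole of $B$. So any compact subset of $B$ lies in $B_x$ for $x$ close to $x_1$. Lemma \ref{lm exhaust} now gives (1) and the first assertion of (2).

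Where the stacks are smooth, the decomposition theorem \cite{BBD} shows that both complexes with rational coefficients are sums of shifted simple perverse sheaves. The multiplicity of such a summand can be read off on any Zariski open set which meets its support. As the $B_x$ cover $B$, all the multiplicities agree.
\end{proof}

\begin{corollary}\label{co semismall}
If $\deg L>2g-2$, then $b:\Mm(G)\to B$ is semismall: the locus where the fibre has dimension at least $j$ has codimension at least $2j$.
\end{corollary}

\begin{proof}
By Proposition \ref{pr small}, $Rb_*\FF[\dim B]$ is locally the restriction of a perverse sheaf to a submanifold of some codimension $c$, shifted by $[-c]$. Such a complex lies in perverse degrees $\ge0$. By Proposition \ref{pr proper} it is self-dual, so it is perverse. The support condition, applied to the top cohomology of the fibres, is the statement.
\end{proof}

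\section{Flat connections}\label{sc flat}

\subsection{Punctured surfaces}

Assume that $k\ge1$ and $2g-2+k>0$. Take $L=\Omega^1_\Sigma(D)$, so that $\deg L\equiv k\pmod 2$ and the residue trivializes $L_{x_i}$. We use the following case of the non-abelian Hodge correspondence. It is due to Simpson \cite{Si} for $\GL(n,\CC)$, and to Biquard, Garc\'ia-Prada and Mundet i Riera for real reductive groups.

\begin{theorem}[\cite{BGM} Theorems 5.1 and 6.6, Table 1 and Section 7]\label{tm nah}
Let $u$ be generic. Then $\Rr(G;\nu,u)$ is homeomorphic to the moduli space of polystable parabolic $G$-Higgs bundles whose weights $\alpha_i$ satisfy $\exp(2\pi\sqrt{-1}\,\alpha_i)=\epsilon_G^{\nu_i}$ and whose graded residues are conjugate to $s_i=\sqrt{-1}\,u_i/4\pi$.
\end{theorem}

The sign of $s_i$ depends on conventions. It is the same for $G$ and $G^\vee$ and plays no role below.

\begin{theorem}\label{tm punctured}
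For $u$ generic, $H^j(\Rr(G;\nu,u),\FF)\cong H^j(\Rr(G^\vee;\nu,u),\FF)$ for all $j$.
\end{theorem}

\begin{proof}
Parabolic bundles with the weights of Theorem \ref{tm nah} are the same as $K$-bundles on $\Sigma_D$ with isotropy $\epsilon_G^{\nu_i}$ (see \cite{BS} and \cite[Section 3]{BGM}). Let $B(s)\subset B$ be the subvariety where the $s_i$ take the values above. The Higgs bundles with the prescribed weights and residues are those of type $1$ lying over $B(s)$, with the framings forgotten.

All of them are stable, since there are no reductions to test. As in the proof of Proposition \ref{pr proper}, a regular semisimple element of $\pP$ does not lie in the sum of the non-negative weight spaces of any non-zero real coweight of $K$. Thus $\Rr(G;\nu,u)$ is homeomorphic to the quotient by $M^k$ of the coarse space of the type $1$ part of $b^{-1}(B(s))$. All the finite groups involved are $2$-groups, so proper base change gives
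\[
H^j(\Rr(G;\nu,u),\FF)\cong H^j\big(B(s),\Kk_G(1,1)\big).
\]
The same holds for $G^\vee$ with the same $B(s)$. Now apply Theorem \ref{tm duality}(1).
\end{proof}

\begin{remark}\label{rm example}
Take $g=0$, $k=4$, $\nu=0$ and $G=\SL(2,\RR)$, so that $G^\vee=\PGL(2,\RR)$. Then $B(s)$ is an affine line of binary quartics. For general $u$, six of them have a double root and the monodromy on the roots is the full symmetric group. The generic fibre for $G$ consists of the sets of roots of even cardinality. The generic fibre for $G^\vee$ consists of all sets of roots, up to complement. So the components have degrees $1,1,6$ over $B(s)$ for $G$, and $1,3,4$ for $G^\vee$. By the Riemann--Hurwitz formula their Poincar\'e polynomials are
\[
1,\quad1,\quad1+7t\qquad\text{and}\qquad1,\quad1+4t,\quad1+3t .
\]
Both lists add up to $3+7t$, but the two spaces are not homotopy equivalent.
\end{remark}

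\subsection{Closed surfaces}

Let $g\ge2$, $D=\emptyset$ and $L=\Omega^1_\Sigma$. Let $\Mm^\irr(G)$ be the stack of $G$-Higgs bundles, with arbitrary invariants, whose associated $G^\CC$-Higgs bundle is stable. It is a smooth Deligne--Mumford stack of dimension $(g-1)\dim\gG=\dim B$. By the non-abelian Hodge correspondence (see \cite{GGM,BGM}), its coarse space is homeomorphic to $\Rr^\irr(G)$.

For each maximal proper Levi subalgebra $\lL$, the Hitchin base of $\lL$ has dimension $(g-1)\dim\lL+1$ and maps finitely to that of $\gG$. Let $B^\ani\subset B$ be the complement of the images. It is the same for $G$ and $G^\vee$, and
\begin{equation}\label{eq ani}
\codim(B\setminus B^\ani)\ge2g-3 .
\end{equation}
A $G^\CC$-Higgs bundle over $B^\ani$ has no reduction to a proper parabolic subgroup. So $b^{-1}(B^\ani)$ is open in $\Mm^\irr(G)$.

\begin{lemma}\label{lm codim}
The complement of $b^{-1}(B^\ani)$ in $\Mm^\irr(G)$ has codimension at least $g-d$.
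\end{lemma}

\begin{proof}
Let $Z$ be an irreducible component of the complement, with its reduced structure.

Suppose first that $\Delta(a)\not\equiv0$ at its general point. Let $Z'\subset B\setminus B^\ani$ be its image and let $j$ be the dimension of the general fibre of $Z\to Z'$. Regard these Higgs bundles as twisted by $\Omega^1_\Sigma(y)$ for some $y\in\Sigma$, with one orbifold point, placed generally, at which the isotropy acts trivially. By \eqref{eq dim} the new base has dimension $\dim B+d$. Corollary \ref{co semismall} gives $\dim Z'+2j\le\dim B+d$. By \eqref{eq ani},
\[
\codim Z=\dim B-\dim Z'-j\ge g-\tfrac12(d+3).
\]
Since $d\ge2$ and the codimension is an integer, it is at least $g-d$.

Suppose now that $\Delta(a)\equiv0$ on $Z$. Stratify the hypersurface $\{\Delta\circ\chi=0\}$ by finitely many smooth $K\times\CC^*$-invariant subvarieties of pure dimension. Let $J$ be the stratum containing the generic value of $\Phi$ on $Z\times\Sigma$, and take a general point $(E,\Phi)$ of $Z$. Let $\Zz\subset E(\pP)$ be the kernel of $\ad\Phi$. Through the Killing form, the conormal spaces of $J$ generate a subbundle $\Cc\subset\Zz$ of rank $c\ge1$.

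The cokernel of $\ad\Phi:E(\kK)\to E(\pP)\otimes\Omega^1_\Sigma$, modulo torsion, is $\Zz^*\otimes\Omega^1_\Sigma$. The tangent space of $\Mm^\irr(G)$ is the first hypercohomology of this complex, so it maps onto $H^0(\Zz^*\otimes\Omega^1_\Sigma)$. The Higgs fields in $Z$ take values in the closure of $J$. Hence the tangent space of $Z$ is killed by the further map to $H^0(\Cc^*\otimes\Omega^1_\Sigma)$. By Serre duality the cokernel of this further map has dimension at most $h^0(\Zz/\Cc)$. Therefore
\[
\codim Z\ge h^0(\Cc^*\otimes\Omega^1_\Sigma)-h^0(\Zz/\Cc)\ge c(g-1)-\deg\Cc-h^0(\Zz/\Cc).
\]

The Higgs bundle $(E(\gG),\ad\Phi)$ is semistable of degree $0$, so every subsheaf of $\Zz$ has degree at most $0$. Thus the subsheaf $\mathcal F\subset\Zz/\Cc$ generated by global sections has degree at most $-\deg\Cc$. It contains a trivial subsheaf of the same rank, and so
\[
h^0(\Zz/\Cc)=h^0(\mathcal F)\le\deg\mathcal F+\rk\mathcal F\le-\deg\Cc+d-c .
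\]
It follows that $\codim Z\ge cg-d\ge g-d$.
\end{proof}

\begin{theorem}\label{tm closed}
For $j\le2(g-d-1)$, one has $H^j(\Rr^\irr(G),\QQ)\cong H^j(\Rr^\irr(G^\vee),\QQ)$.
\end{theorem}

\begin{proof}
Removing a closed substack of codimension at least $c$ from a smooth stack does not change the cohomology in degrees at most $2c-2$. By Lemma \ref{lm codim}, in the stated range
\[
H^j(\Rr^\irr(G),\QQ)\cong H^j(B^\ani,Rb_*\QQ),
\]
and likewise for $G^\vee$. Both stacks are smooth over $B^\ani$, so Theorem \ref{tm duality}(2) applies.
\end{proof}

\end{document}
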